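\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}{Example}[section]

\newcommand{\T}{\mathcal{T}}
\newcommand{\euf}{\mathcal{EUF}}
\newcommand{\larat}{\mathcal{LA}(\mathbb{Q})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Itp}{\mathrm{Itp}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ie}{\textsf{ie}}
\newcommand{\defas}{\mathrel{:=}}

\title{The Cost of Mixed Equalities in Craig Interpolation\\ for Satisfiability Modulo Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cimatti, Griggio and Sebastiani showed how to extract Craig interpolants, with linear overhead, from proofs produced by Delayed Theory Combination. Their theorem needs convex theories and proofs of a special shape, called \ie-local. In this paper, we determine what happens without these two hypotheses.

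First, we give an algorithm for arbitrary proofs over equality-interpolating theories, convex or not. It is linear in the \ie-local convex case. In general, its output is within a polynomial factor of $(1+W/k)^k$, where $k$ is the number of mixed equalities and $W$ is the number of shared terms that the theory lemmas supply for them. Second, we prove an unconditional lower bound of $(W/k)^k$, so the algorithm is optimal in the worst case. Third, we show that no richer representation of interpolants, not even Boolean circuits, restores a polynomial bound, unless Learning with Errors in dimension $n$ can be solved by circuits of size $2^{O(\sqrt n\log n)}$. Under the same assumption, Res(2) has no feasible interpolation and Resolution is not weakly automatable. This gives a conditional answer to a question studied by Atserias and Bonet.
\end{abstract}

\section{Introduction}

Many verification methods based on Satisfiability Modulo Theories (SMT) need a Craig interpolant for an inconsistent pair of formulas $(A,B)$. The usual way to obtain one is to annotate a resolution proof of unsatisfiability. This takes linear time when each atom of the proof is written in the vocabulary of $A$ or in that of $B$.

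Theory combination breaks this condition. In Delayed Theory Combination (DTC) \cite{dtc}, the SAT solver reasons about equalities between the variables that two theories have in common. Such an equality may be \emph{mixed}: one side occurs only in $A$, and the other only in $B$. Cimatti, Griggio and Sebastiani \cite[\S6.2]{cgs} proved that mixed equalities can be eliminated at linear cost, provided that the theories are convex and equality-interpolating and that the proof is \ie-local. They left non-convex theories and more general proofs to future work.

Later methods accept larger classes of proofs \cite{gkt,brst,chn} or of theories \cite{bgr}. To our knowledge, however, the worst-case cost of interpolating an arbitrary DTC proof has not been determined. The most desirable answer would be a polynomial bound with no hypothesis on the proof. We show that this is false, and we find the correct bound. Our contributions are the following.

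\begin{enumerate}
\item An interpolation algorithm for all DTC proofs over equality-interpolating theories, with no convexity assumption (Theorem~\ref{thm:upper}). It calls the theory solvers only on single lemmas. Its output has size $O(\|\Pi\|^2(1+W/k)^k)$, where $\|\Pi\|$ is the size of the proof and of the data returned for its lemmas. It recovers the linear bound of \cite{cgs} as a special case (Corollary~\ref{cor:ielocal}).

\item A matching lower bound (Theorem~\ref{thm:lower}). For all $k$ and $d$, there are proofs over $\euf\cup\larat$ of size $O(kd)$, with $W=kd$, such that every interpolant has at least $d^k$ distinct subterms.

\item A superpolynomial lower bound for every representation of interpolants that can be evaluated efficiently, including DAGs with if-then-else terms (Theorem~\ref{thm:lwe}). It assumes that Learning with Errors (LWE) is $2^{n^\delta}$-hard for some $\delta>1/2$.

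\item Under the same assumption, the failure of feasible interpolation for Res(2) and of weak automatability for Resolution (Corollary~\ref{cor:res}).
\end{enumerate}

\noindent\textbf{Content.} In \S\ref{sec:bg} we fix the notation and review earlier methods. The algorithm is presented in \S\ref{sec:alg}, and its optimality is proved in \S\ref{sec:lower}. In \S\ref{sec:lwe} we give the reduction from LWE and its propositional consequences. In \S\ref{sec:concl} we state what remains open. Further related work is discussed next to the results it concerns.

\section{Background and state-of-the-art}\label{sec:bg}

\subsection{Resolution proofs with DTC}

Let $\T=\T_1\cup\T_2$ be a combination of two theories with equality, and let $\models$ denote entailment in $\T$. Our examples use uninterpreted functions ($\euf$) and linear rational arithmetic ($\larat$). Let $A$ and $B$ be quantifier-free CNF formulas, in which each atom is a Boolean variable or belongs to one of the two theories. A variable that occurs in atoms of both theories is an \emph{interface variable}, and an equality between two of them is an \emph{interface equality}.

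As in \cite{cgs}, $\phi\preceq A$ means that the variables and uninterpreted symbols of $\phi$ occur in $A$. A term or formula $\phi$ is \emph{shared} if $\phi\preceq A$ and $\phi\preceq B$. An \emph{interpolant} for $(A,B)$ is a shared quantifier-free formula $I$ with $A\models I$ and $B\models\neg I$. Its size is the number of nodes of its DAG. Until \S\ref{sec:lwe}, terms are ordinary first-order terms, without if-then-else.

A \emph{DTC proof} $\Pi$ for $(A,B)$ is a resolution DAG whose root is the empty clause $\bot$. Each leaf is a clause of $A$, a clause of $B$, or a \emph{lemma}, that is, a $\T_i$-valid clause for $i=1$ or $i=2$. Each atom is an atom of $A$, an atom of $B$, or an interface equality. No other restriction is imposed.

An atom $p$ is a \emph{$B$-atom} if $p\preceq B$, and an \emph{$A$-atom} if $p\preceq A$ and $p\not\preceq B$. Every remaining atom is a \emph{mixed equality} $e$, of the form $(a_e=b_e)$, where $a_e$ occurs only in $A$ and $b_e$ only in $B$. A clause is \emph{mixed} if it contains a mixed equality, and \emph{unmixed} otherwise. For a clause $C$, we write $\overline{C}^A$ for the conjunction of the negations of its literals on $A$-atoms. We define $\overline{C}^B$ in the same way.

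\subsection{Interpolation in SMT}\label{sec:standard}

A \emph{partial interpolant} of an unmixed clause $C$ is a shared formula $I_C$ such that
\[
A\wedge\overline{C}^A\models I_C\qquad\text{and}\qquad B\wedge\overline{C}^B\models\neg I_C .
\]
Thus $I_\bot$ is an interpolant. The following rules, due to McMillan \cite{mcm} and based on work of Pudl\'ak \cite{pud97}, produce partial interpolants.
\begin{itemize}
\item If $C\in A$, then $I_C$ is the disjunction of the literals of $C$ on $B$-atoms. If $C\in B$, then $I_C\defas\top$.
\item If $C$ is the resolvent of $C_1$ and $C_2$, then $I_C\defas I_{C_1}\vee I_{C_2}$ when the pivot is an $A$-atom, and $I_C\defas I_{C_1}\wedge I_{C_2}$ when it is a $B$-atom.
\end{itemize}

\subsection{Interpolation with mixed equalities}\label{sec:prior}

Yorsh and Musuvathi \cite{ym} replace an entailed mixed equality $(a=b)$ by $(a=t)\wedge(t=b)$ for a shared term $t$. We use their condition in a disjunctive form, which does not presuppose convexity.

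\begin{defn}[Equality-interpolating theory]\label{def:ei}
A theory is \emph{equality-interpolating} if it has quantifier-free interpolants and the following holds for all $A$ and $B$. Let $\alpha\preceq A$ and $\beta\preceq B$ be conjunctions of literals, and let $P$ be a finite set of mixed equalities with $\alpha\wedge\beta\models\bigvee_{e\in P}e$. Then there are $w\ge0$, equalities $e_1,\dots,e_w\in P$ (not necessarily distinct) and shared terms $t_1,\dots,t_w$ such that
\[
\alpha\wedge\beta\models\bigvee_{j=1}^w\big((a_{e_j}=t_j)\wedge(t_j=b_{e_j})\big).
\]
\end{defn}

For convex theories this is the condition used in \cite{ym,cgs}, and it holds for $\euf$ and $\larat$. The non-convex case is studied by Bruttomesso, Ghilardi and Ranise \cite{bgr}, who identify strong sub-amalgamation as the exact requirement for combining quantifier-free interpolation.\footnote{Strong sub-amalgamation implies the condition on terms in Definition~\ref{def:ei}, when the non-shared symbols are variables and some shared term exists. Amalgamate a model of $\alpha\wedge\beta$ with a copy of itself over the substructure generated by the shared terms. Read the variables of $A$ in the first copy and those of $B$ in the second. Then $\alpha\wedge\beta$ holds in the amalgam, hence so does some $e\in P$. Since the amalgam is strong, $a_e$ and $b_e$ equal a common shared term in the original model. Compactness gives a finite list.}

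A proof is \emph{\ie-local} \cite{cgs} if its interface equalities are confined to subproofs of the following form. The subproof is a chain $L_0,L_1,\dots,L_r$, where $L_0$ is a lemma and $L_r$ contains no interface equality. Each $L_s$ with $s\geq 1$ is the resolvent of $L_{s-1}$ and a lemma $\Theta_s$. The lemma $\Theta_s$ has exactly one positive interface equality, which is the pivot. For convex equality-interpolating theories, \cite{cgs} rewrites each chain into one of linear size without mixed equalities.

Goel, Krsti\'c and Tinelli \cite{gkt} extend this to the class of almost-colorable proofs; their method is incomplete for non-convex theories. Bruttomesso et al.\ \cite{brst} move mixed pivots towards the leaves of any proof. This can take exponential time, and it needs an interpolation procedure for the combined theory. Christ, Hoenicke and Nutz \cite{chn} interpolate unrestricted proofs for uninterpreted functions with linear arithmetic, by substituting partial interpolants into one another. We are not aware of a size bound for their scheme.

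\section{From arbitrary DTC proofs to interpolants}\label{sec:alg}

In this Section, we first describe the information that we need about each lemma (\S\ref{sec:split}). We then show how to assemble it along the proof (\S\ref{sec:assemble}).

\subsection{Splitting the theory lemmas}\label{sec:split}

Let $\Theta$ be a $\T_i$-lemma. Let $H(\Theta)$ and $P(\Theta)$ be the sets of mixed equalities that occur in it negatively and positively. Following \cite{chn}, we introduce a fresh variable $x_h$ for each $h\in H(\Theta)$, and count it as shared. Put
\[
\alpha_\Theta\defas\overline{\Theta}^A\wedge\bigwedge_{h\in H(\Theta)}(a_h=x_h),\qquad
\beta_\Theta\defas\overline{\Theta}^B\wedge\bigwedge_{h\in H(\Theta)}(x_h=b_h).
\]
Since $\Theta$ is valid, $\alpha_\Theta\wedge\beta_\Theta$ entails $\bigvee_{e\in P(\Theta)}e$ in $\T_i$.

\begin{defn}[Splitting]
A \emph{splitting} of $\Theta$ consists of pairs $(e_1,t_1),\dots,(e_w,t_w)$ and a formula $F$. Here $w\geq0$, $e_j\in P(\Theta)$, the terms $t_j$ and the quantifier-free formula $F$ are shared, and $F$ may contain fresh Boolean variables $\pi_1,\dots,\pi_w$. We require
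\begin{align}
\alpha_\Theta\wedge\textstyle\bigwedge_j\big((a_{e_j}=t_j)\to\pi_j\big)&\models F,\label{eq:s1}\\
\beta_\Theta\wedge\textstyle\bigwedge_j\big((t_j=b_{e_j})\to\neg\pi_j\big)&\models\neg F.\label{eq:s2}
\end{align}
\end{defn}

\begin{lemma}\label{lem:split}
If $\T_i$ is equality-interpolating, then every $\T_i$-lemma has a splitting. If $\T_i$ is also convex, it has one with $w\le1$.
\end{lemma}

\begin{proof}
Take the pairs given by Definition~\ref{def:ei}. The left-hand sides of \eqref{eq:s1} and \eqref{eq:s2} are jointly inconsistent, since together they imply $\pi_j\wedge\neg\pi_j$ for some $j$. Let $F$ be an interpolant for them, with the $\pi_j$ counted as shared.

Now let $\T_i$ be convex. If $\alpha_\Theta\wedge\beta_\Theta$ is inconsistent, take $w=0$. Otherwise it entails a single $e\in P(\Theta)$. Apply Definition~\ref{def:ei} to $\{e\}$. By convexity again, $\alpha_\Theta\wedge\beta_\Theta$ entails $(a_e=t)$, and hence $(t=b_e)$, for one of the resulting terms $t$.
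\end{proof}

In the convex case with $w=1$, one can take $F\defas I_1\vee(I_2\wedge\pi_1)$. Here $I_1$ is an interpolant for $(\alpha_\Theta\wedge(a_e\ne t),\beta_\Theta)$ and $I_2$ is one for $(\alpha_\Theta,\beta_\Theta\wedge(t\neq b_e))$. So the existing procedures for conjunctions of literals suffice.

From now on, each lemma of $\Pi$ comes with a fixed splitting. We write $\|\Pi\|$ for the number of nodes of $\Pi$ plus the total size of its leaves and splittings. Thus the cost of interpolating single lemmas, which depends on the theory, is counted as part of the input.

\subsection{Eliminating the mixed equalities}\label{sec:assemble}

An \emph{exit} is an unmixed node whose pivot is a mixed equality. Exits are the only unmixed inner nodes that the rules of \S\ref{sec:standard} do not cover. The \emph{region} $\R_C$ of an exit $C$ consists of $C$ and the mixed nodes that can be reached from $C$, going towards the leaves, through mixed nodes only. All leaves of $\Pi$ that lie in $\R_C$ are lemmas. A \emph{dominator} of $D\in\R_C$ is a node that lies on every path from $C$ to $D$ inside $\R_C$. In particular, $C$ and $D$ are dominators of $D$.

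The idea is to treat a mixed equality as false until some lemma supplies a shared term for it. At that point we record the term, treat the equality as true, and traverse the region again.

The record is called a \emph{context}. It is a partial map $\gamma$ that sends a mixed equality $e$ to some $(\Theta,j)$, where $\Theta\in\R_C$ is a lemma whose $j$-th pair is of the form $(e,t_j)$. Contexts are built from the empty one, and $e\mapsto(\Theta,j)$ is added only when $H(\Theta)\subseteq\dom\,\gamma$. Therefore the equations
\begin{equation}\label{eq:tau}
\tau_\gamma(e)\defas t_j[x_h\mapsto\tau_\gamma(h)]_{h\in H(\Theta)},\qquad\text{where }\gamma(e)=(\Theta,j),
\end{equation}
have acyclic dependencies. They define shared terms $\tau_\gamma(e)$, free of the variables $x_h$. These terms depend only on $\gamma$, and not on the order in which $\gamma$ was built.

A clause is \emph{$\gamma$-active} if all its negative mixed equalities are in $\dom\,\gamma$ and none of its positive ones is. Unmixed clauses are always active.

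\medskip\noindent
\begin{minipage}{\linewidth}
\hrule\smallskip
\textbf{Algorithm 1: Interpolant generation from an arbitrary DTC proof}
\smallskip\hrule\medskip
Visit the unmixed nodes $C$ of $\Pi$ from the leaves to the root. If $C$ is a lemma, let $I_C$ be the formula $F$ of its splitting. If $C$ is an exit, let $I_C\defas\Itp(C,\emptyset)$. Otherwise, use the rules of \S\ref{sec:standard}. Output $I_\bot$.

\smallskip
For a fixed exit $C$ and a $\gamma$-active node $D$, the formula $\Itp(D,\gamma)$ is computed as follows, and is cached.
\begin{enumerate}
\item If $D\notin\R_C$, so that $D$ is unmixed, return $I_D$.
\item If the pivot of $D$ is a mixed equality $e$, return $\Itp(D',\gamma)$. Here $D'$ is the premise with pivot literal $\neg e$ if $e\in\dom\,\gamma$, and the premise with pivot literal $e$ otherwise.
\item If $D$ has premises $D_1,D_2$ and another pivot, return $\Itp(D_1,\gamma)\vee\Itp(D_2,\gamma)$ for an $A$-atom, and $\Itp(D_1,\gamma)\wedge\Itp(D_2,\gamma)$ for a $B$-atom.
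\item If $D$ is a lemma $\Theta$, consider its splitting. For each $j$, let $\gamma_j\defas\gamma\cup\{e_j\mapsto(\Theta,j)\}$, and let $D_j$ be the $\gamma_j$-active dominator of $\Theta$ closest to $\Theta$. Return
\[
F[x_h\mapsto\tau_\gamma(h),\ \pi_j\mapsto\Itp(D_j,\gamma_j)]_{h,j}.
\]
\end{enumerate}
\hrule
\end{minipage}
\medskip

All recursive calls are on active nodes, because the literals of a premise other than its pivot literal occur in the resolvent. In step (4), activity gives $H(\Theta)\subseteq\dom\,\gamma$ and $e_j\notin\dom\,\gamma$. The node $D_j$ exists because $C$ is always active.

\begin{example}
Let $e$ be $(a=b)$, and let
\begin{align*}
A&\defas(\neg p\vee(a=f(c)))\wedge(p\vee(a=g(c)))\wedge(a\le1),\\
B&\defas(\neg p\vee(b=f(c)))\wedge(p\vee(b=g(c)))\wedge\neg(b\le1).
\end{align*}
The lemma $\neg(a=f(c))\vee\neg(b=f(c))\vee e$ has the splitting with pair $(e,f(c))$ and $F=\pi_1$. Resolving it with two input clauses gives $\neg p\vee e$. In the same way we obtain $p\vee e$, and then $e$. The lemma $\neg e\vee\neg(a\le1)\vee(b\le1)$ has $w=0$ and $F=(x_e\le1)$. It gives $\neg e$, and hence $\bot$.

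This proof is not \ie-local, and its only exit is $\bot$. In the empty context, the algorithm follows the derivation of $e$. At each of the first two lemmas, it restarts from $\bot$ with a term for $e$, and follows the derivation of $\neg e$. After removing constants, the result is $(\neg p\vee(f(c)\le1))\wedge(p\vee(g(c)\le1))$.
\end{example}

For an exit $C$, let $w_C(e)$ be the number of pairs with first component $e$ in the splittings of the lemmas of $\R_C$. Let $\|\R_C\|$ be the number of nodes of $\R_C$ plus the size of these splittings.

\begin{theorem}\label{thm:upper}
Let $\T_1$ and $\T_2$ be equality-interpolating, and let $\Pi$ be any DTC proof for $(A,B)$. Then Algorithm~1 outputs an interpolant of size
\[
O\Big(\|\Pi\|+\sum_{C\text{ exit}}\|\R_C\|\prod_e\big(1+w_C(e)\big)\Big),
\]
in time polynomial in this bound. In particular, if $\Pi$ contains $k\ge1$ mixed equalities and its splittings contain $W$ pairs in total, then the size is
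\[
O\big(\|\Pi\|^2\,(1+W/k)^k\big).
\]
\end{theorem}

\begin{proof}
For an unmixed lemma we have $w=0$, and \eqref{eq:s1}--\eqref{eq:s2} say that $F$ is a partial interpolant. So it is enough to prove correctness at an exit $C$, assuming it for the unmixed nodes visited earlier.

For $D\in\R_C$, let $\mathcal D(D)$ be the set of its dominators. For a premise $D\notin\R_C$, put $\mathcal D(D)\defas\{D\}$. Define
\begin{align*}
A_{D,\gamma}&\defas A\wedge\bigwedge_{D'\in\mathcal D(D)}\overline{D'}^A\wedge\bigwedge_{e\in\dom\,\gamma}(a_e=\tau_\gamma(e)),\\
B_{D,\gamma}&\defas B\wedge\bigwedge_{D'\in\mathcal D(D)}\overline{D'}^B\wedge\bigwedge_{e\in\dom\,\gamma}(\tau_\gamma(e)=b_e).
\end{align*}
We claim that, for every call made by the algorithm,
\begin{equation}\label{eq:inv}
A_{D,\gamma}\models\Itp(D,\gamma)\qquad\text{and}\qquad B_{D,\gamma}\models\neg\Itp(D,\gamma).
\end{equation}
The proof is by induction on the number of mixed equalities outside $\dom\,\gamma$, and then on the height of $D$. This order also shows that the recursion terminates. If $D'$ is a premise of $D\in\R_C$, then $\mathcal D(D')\subseteq\mathcal D(D)\cup\{D'\}$. Hence $A_{D,\gamma}\wedge\overline{D'}^A\models A_{D',\gamma}$, and similarly for $B$. We go through the four steps.
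\begin{enumerate}
\item The claim holds because $I_D$ is a partial interpolant.

\item Since the pivot is mixed, $\overline D^A\models\overline{D'}^A$ and $\overline D^B\models\overline{D'}^B$. The claim follows from the one for $D'$.

\item Suppose that the pivot is an $A$-atom. Then $\overline D^A\models\overline{D_1}^A\vee\overline{D_2}^A$ and $\overline D^B\models\overline{D_1}^B\wedge\overline{D_2}^B$. So $A_{D,\gamma}$ entails the disjunction of the two recursive results, and $B_{D,\gamma}$ refutes both of them. The case of a $B$-atom is dual.

\item Let $\sigma$ be the substitution $x_h\mapsto\tau_\gamma(h)$, and let $J_j\defas\Itp(D_j,\gamma_j)$. By definition, $A_{\Theta,\gamma}\models\alpha_\Theta\sigma$. Every dominator of $D_j$ is a dominator of $\Theta$, and $\tau_{\gamma_j}$ extends $\tau_\gamma$ by $e_j\mapsto t_j\sigma$. Hence, by induction,
\[
A_{\Theta,\gamma}\wedge(a_{e_j}=t_j\sigma)\models A_{D_j,\gamma_j}\models J_j .
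\]
Thus $A_{\Theta,\gamma}$ entails the left-hand side of \eqref{eq:s1}, after applying $\sigma$ and replacing each $\pi_j$ by $J_j$. Entailment is preserved by substitution, so $A_{\Theta,\gamma}$ entails the returned formula. In the same way, $B_{\Theta,\gamma}\models\beta_\Theta\sigma$ and $B_{\Theta,\gamma}\wedge(t_j\sigma=b_{e_j})\models\neg J_j$. By \eqref{eq:s2}, $B_{\Theta,\gamma}$ refutes the returned formula.
\end{enumerate}
All returned formulas are shared, and contain none of the variables $x_h,\pi_j$. For $D=C$ and $\gamma=\emptyset$, \eqref{eq:inv} therefore says that $I_C$ is a partial interpolant.

As for the size, a context leaves each $e$ undefined or chooses one of $w_C(e)$ pairs for it. So there are at most $\prod_e(1+w_C(e))$ contexts. By \eqref{eq:tau}, the result of a call depends only on $(D,\gamma)$, so each call is evaluated once. It creates at most one node in steps (1)--(3), and one copy of a splitting in step (4). This gives the first bound, and the bound on time. The second follows because there are at most $\|\Pi\|$ exits, $\|\R_C\|\le\|\Pi\|$, and $\prod_e(1+w_C(e))\le(1+W/k)^k$ by the inequality of arithmetic and geometric means.
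\end{proof}

The size is thus polynomial whenever each region has a bounded number of mixed equalities, whatever the shape of the proof. The next statement shows that the bound of \cite{cgs} is preserved. As there, we count each chain separately, as a tree.

\begin{corollary}\label{cor:ielocal}
If $\Pi$ is \ie-local and all splittings have $w\le1$, as is possible for convex theories, then the output of Algorithm~1 has size $O(\|\Pi\|)$.
\end{corollary}

\begin{proof}
Consider a chain. A positive interface equality in some $L_s$ would survive until $L_r$, so no $L_s$ contains one. Regions consist of disjoint segments of chains, with some of their side lemmas.

Consider a call on $L_s$, $s\geq1$, with context $\gamma$. If the pivot is not mixed, then $P(\Theta_s)=\emptyset$. So the call on $\Theta_s$ makes no further call, and the algorithm moves to $L_{s-1}$. If the pivot is mixed and lies in $\dom\,\gamma$, the algorithm moves directly to $L_{s-1}$. Otherwise it calls $\Theta_s$, which makes at most one further call. That call is on $L_s$, which is still active, and the pivot is now in the context. Finally, a call on $L_0$ makes no further call. Hence each $L_s$ is visited at most twice, and each lemma at most once.
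\end{proof}

\subsection{Discussion}

Algorithm~1 combines the shared terms of \cite{ym} with the placeholder variables of \cite{chn}. Recursion on a newly shared term also appears in \cite{bgr}, where it is driven by the input formulas. The new ingredient is the use of contexts to traverse a given proof. An equality receives a term at most once along each branch of the recursion, however often the proof resolves on it. Moreover, branches that make the same choices in different orders are merged. These two facts give the bound of Theorem~\ref{thm:upper}.

\section{A matching lower bound}\label{sec:lower}

We now show that the exponential factor in Theorem~\ref{thm:upper} cannot be avoided by any algorithm. Convex theories and very simple proofs already force it.

\begin{theorem}\label{thm:lower}
For all $k,d\ge1$ there are a pair $(A,B)$ over $\euf\cup\larat$ and a tree-like DTC proof $\Pi$ for it with $\|\Pi\|=O(kd)$, $k$ mixed equalities and $W=kd$, such that every interpolant for $(A,B)$ has at least $d^k$ distinct subterms.
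\end{theorem}

\begin{proof}
The shared symbols are a variable $c$, unary function symbols $f_1,\dots,f_d$, and Boolean variables $p_{ij}$ for $i\in[k]$ and $j\in[d]$. Write $a_0$ and $b_0$ for $c$, and let
\begin{align*}
A&\defas(a_k\le1)\wedge\bigwedge_i\Big((0\le a_i)\wedge\bigvee_jp_{ij}\Big)\wedge\bigwedge_{i,j}\big(\neg p_{ij}\vee(a_i=f_j(a_{i-1}))\big),\\
B&\defas\neg(b_k\le1)\wedge\bigwedge_i(0\le b_i)\wedge\bigwedge_{i,j}\big(\neg p_{ij}\vee(b_i=f_j(b_{i-1}))\big).
\end{align*}
For $i\in[k]$, the atom $e_i\defas(a_i=b_i)$ is a mixed interface equality.

\emph{The proof.} For each $i$ and $j$, take the $\euf$-lemma
\[
\neg e_{i-1}\vee\neg(a_i=f_j(a_{i-1}))\vee\neg(b_i=f_j(b_{i-1}))\vee e_i ,
\]
where $\neg e_0$ is omitted. It has a splitting with $F=\pi_1$ and the single pair $(e_i,f_j(x_{e_{i-1}}))$, or $(e_1,f_j(c))$ when $i=1$. Two resolutions with input clauses give $\neg p_{ij}\vee\neg e_{i-1}\vee e_i$. Resolving these $d$ clauses with $\bigvee_jp_{ij}$ gives $\neg e_{i-1}\vee e_i$. We then derive $e_k$. The $\larat$-lemma $\neg e_k\vee\neg(a_k\le1)\vee(b_k\le1)$, which has $w=0$ and $F=(x_{e_k}\le1)$, leads to $\bot$.

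\emph{The bound.} Let $I$ be an interpolant. Assign distinct positive integers $\nu(u)$ to the words $u$ over $[d]$ of length less than $k$. Define a structure $\mathcal M$ over $\mathbb Q$ as follows. The value of $c$ is $\nu$ of the empty word. We set $f_j(\nu(u))\defas\nu(uj)$ for $|u|<k-1$, and $f_j$ is $0$ everywhere else. Terms contain no Boolean variables, so each subterm of $I$ has a fixed value in $\mathcal M$.

Fix $u\in[d]^{k-1}$ and $j\in[d]$. We claim that $I$ has a subterm $f_j(t)$ in which $t$ has value $\nu(u)$. Suppose not, and let $\mathcal M'$ be obtained from $\mathcal M$ by setting $f_j(\nu(u))\defas2$. By induction on terms, all subterms of $I$ have the same values in $\mathcal M$ and $\mathcal M'$.

Make $p_{ij'}$ true exactly when $j'$ is the $i$-th letter of $uj$. For $i<k$, give $a_i$ and $b_i$ the value of $\nu$ on the first $i$ letters of $u$. Then $A$ holds in $\mathcal M$ with $a_k=0$, and $B$ holds in $\mathcal M'$ with $b_k=2$. So $I$ is true in $\mathcal M$ and false in $\mathcal M'$, a contradiction.

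The $d^k$ choices of $(u,j)$ give distinct subterms.
\end{proof}

For $d\ge k$ we have $(1+d)^k\le 3d^k$, so the bounds of Theorems~\ref{thm:upper} and~\ref{thm:lower} differ by a factor $O(\|\Pi\|^2)$. In terms of $\|\Pi\|$ alone, the worst case is $2^{\Theta(\|\Pi\|)}$: use $d=2$ for the lower bound and $(1+W/k)^k\le\exp(W)$ for the upper bound. By Corollary~\ref{cor:ielocal}, every \ie-local proof for this pair has size $\Omega(d^k)$, splittings included. Restricting a solver to \ie-local proofs can thus cost an exponential factor.

These formulas are a variant of the diamond formulas \cite{ssb}. Related growth of uniform interpolants in $\euf$, and conditional DAGs as a remedy, are discussed in \cite{ggk}. Indeed, if-then-else terms remove the growth in our example. Let $t_0\defas c$, and let $t_i$ select $f_j(t_{i-1})$ for the first $j$ such that $p_{ij}$ is true. Then $\bigwedge_i\bigvee_jp_{ij}\wedge(t_k\le1)$ is an interpolant of size $O(kd)$. One may therefore hope that a richer syntax always allows polynomial size. The next Section rules this out, under a lattice assumption.

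\section{From lattice problems to DTC interpolation}\label{sec:lwe}

In this Section the only shared symbols of $A$ and $B$ are Boolean variables. An interpolant, in any syntax, then defines a Boolean function, and we bound the circuit size of that function. Such a bound carries over, up to a polynomial, to every representation that can be evaluated in polynomial time.

\subsection{Background}

Logarithms are in base two. For a dimension $n$, let
\[
q\defas n^2,\qquad m\defas\lfloor n\log q\rfloor+1,\qquad \Delta\defas\lceil\sqrt n\log n\rceil .
\]
Fix a constant $c_0\geq 2$, and let $\chi$ be the discrete Gaussian on $\Z$ with weights proportional to $\exp(-\pi z^2/(c_0^2n))$. The LWE problem \cite{regev} asks to distinguish the following two distributions on pairs $(M,y)\in\Z_q^{m\times n}\times\Z_q^m$. In the first, $M$ and $s\in\Z_q^n$ are uniform and $y=Ms+\varepsilon$, where $\varepsilon$ is drawn from $\chi^m$. In the second, $(M,y)$ is uniform.

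Let $\mathsf H(n)$ be the least size of a circuit that distinguishes the two distributions with advantage at least $1/2$. No attack of cost $2^{o(n)}$ is known. We refer to \cite{vardi} for a discussion of hardness assumptions with this modulus and noise.

For $z\in\Z_q$, let $|z|$ be the distance from $z$ to $0$ modulo $q$. Write $M_i$ for the $i$-th row of $M$. We say that $(M,y)$ is
\begin{itemize}
\item \emph{close} if some $s\in\Z_q^n$ satisfies $|y_i-\langle M_i,s\rangle|\le\Delta$ for all $i$;
\item \emph{far} if some $r\in\{-1,0,1\}^m$ satisfies $\sum_ir_iM_i=0$ and $|\sum_ir_iy_i|>m\Delta$.
\end{itemize}

\begin{lemma}\label{lem:closefar}
An LWE pair is close with probability $1-o(1)$. A uniform pair is far with probability $1-o(1)$.
\end{lemma}

\begin{proof}
The Gaussian tail bound gives $\Pr[|\varepsilon_i|>\Delta]=\exp(-\Omega(\log^2n))$. A union bound over $i$ proves the first claim.

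Since $2^m>q^n$, two distinct sets of row indices have the same row sum. Their difference is a nonzero $r\in\{-1,0,1\}^m$ with $\sum_ir_iM_i=0$, and we choose it as a function of $M$ alone. Some $r_i$ is $\pm1$, so $\sum_ir_iy_i$ is uniform when $y$ is uniform and independent of $M$. It is within $m\Delta$ of $0$ with probability at most $(2m\Delta+1)/q=O(\log^2n/\sqrt n)$.
\end{proof}

\subsection{Encoding the two witnesses}

Let $\ell\defas\lceil\sqrt n\rceil$ and $V\defas\Z_q^\ell$. We pad vectors of length $n$ with zeros and cut them into $\ell$ blocks from $V$. The $h$-th blocks of $M_i$ and $s$ are denoted by $M_i^h$ and $s^h$. Below, $h\in[\ell]$, $u,v\in V$, $c,g,z,\eta\in\Z_q$ and $\rho\in\{-1,0,1\}$. The index $i$ ranges over $[m]$, and may also be $0$ in the variables $U$ and $S$. We use the following Boolean variables, listed with their intended meanings.
\[
\begin{array}{lll}
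\text{shared:}& X_{i,h,v} & M_i^h=v\\
& Y_{i,\eta} & y_i=\eta\\[2pt]
\text{only in $A$:}& T_{h,u,c} & \langle u,s^h\rangle=c\\
& G_{i,h,g} & \langle M_i^h,s^h\rangle=g\\[2pt]
\text{only in $B$:}& R_{i,\rho} & r_i=\rho\\
& U_{i,h,u} & \sum_{j\le i}r_jM_j^h=u\\
& S_{i,z} & \sum_{j\le i}r_jy_j=z
\end{array}
\]
The formula $A^\circ$ consists of all clauses of the following forms:
\begin{align}
&\textstyle\bigvee_gG_{i,h,g};\tag{A1}\\
&T_{h,0,0};\qquad\neg T_{h,0,c}\ \text{ for }c\ne0;\tag{A2}\\
&\neg X_{i,h,v}\vee\neg G_{i,h,g}\vee\neg T_{h,u,c}\vee T_{h,u-\rho v,c-\rho g};\tag{A3}\\
&\textstyle\neg Y_{i,\eta}\vee\bigvee_h\neg G_{i,h,g_h}\quad\text{for }|\eta-\sum_hg_h|>\Delta.\tag{A4}
\end{align}
The formula $B^\circ$ consists of the clauses
\begin{align}
&\textstyle\bigvee_vX_{i,h,v};\qquad\bigvee_\eta Y_{i,\eta};\qquad\bigvee_\rho R_{i,\rho};\tag{B1}\\
&\neg U_{0,h,u}\ \text{ for }u\neq0;\qquad U_{m,h,0};\qquad S_{0,0};\qquad\neg S_{m,z}\ \text{ for }|z|\le m\Delta;\tag{B2}\\
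&\neg X_{i,h,v}\vee\neg R_{i,\rho}\vee\neg U_{i,h,u}\vee U_{i-1,h,u-\rho v};\tag{B3}\\
&\neg Y_{i,\eta}\vee\neg R_{i,\rho}\vee\neg S_{i-1,z}\vee S_{i,z+\rho\eta}.\tag{B4}
\end{align}
Both formulas have size $q^{O(\ell)}$. Let $\mu(M,y)$ be the assignment that gives the shared variables their intended meanings. It can be computed from $(M,y)$ in time, and by a circuit of size, $q^{O(\ell)}$.

\begin{lemma}\label{lem:complete}
If $(M,y)$ is close, then $\mu(M,y)$ extends to a model of $A^\circ$. If $(M,y)$ is far, then it extends to a model of $B^\circ$.
\end{lemma}

\begin{proof}
Give the remaining variables their intended meanings for a witness $s$ or $r$. Clauses (A1)--(A3) hold by linearity of the inner product, and (A4) holds because $s$ witnesses closeness. Clauses (B1), (B3) and (B4) hold by the definition of the partial sums, and (B2) holds because $r$ witnesses farness.
\end{proof}

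\subsection{A short refutation}

For $0\le i\le m$, we introduce atoms $E_{i,h,u,c}$ that stand for $U_{i,h,u}\wedge T_{h,u,c}$. They will become the mixed equalities. For the moment we treat them as Boolean variables, subject to
\begin{equation}
\neg E_{i,h,u,c}\vee U_{i,h,u};\qquad
\neg E_{i,h,u,c}\vee T_{h,u,c};\qquad
\neg U_{i,h,u}\vee\neg T_{h,u,c}\vee E_{i,h,u,c}.\tag{E}
\end{equation}

The refutation follows the partial sums $\sum_{j\le i}r_jM_j$. It cannot branch on their values, because there are $q^n$ of them. It branches only on the $\ell$ inner products of their blocks with the blocks of $s$, which take $q^\ell$ values. The atoms $E$ allow a clause to refer to these inner products without fixing the blocks.

\begin{lemma}\label{lem:short}
The clauses of $A^\circ$, $B^\circ$ and \textup{(E)} have a resolution refutation $\Pi^\circ$ that can be constructed in time $q^{O(\ell)}$.
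\end{lemma}

\begin{proof}
We use weakening freely, since it can be removed from a refutation without increasing its size. For $\mathbf c=(c_1,\dots,c_\ell)\in\Z_q^\ell$, define the clauses
\[
D_{i,h,c}\defas\bigvee_{u\in V}\ \bigvee_{c'\ne c}E_{i,h,u,c'},\qquad
K_i(\mathbf c,z)\defas\neg S_{i,z}\vee\bigvee_hD_{i,h,c_h}.
\]
Intuitively, $D_{i,h,c}$ says that the $h$-th inner product at stage $i$ differs from $c$. Call $(\mathbf c,z)$ \emph{$i$-good} if $|z-\sum_hc_h|\le i\Delta$. We derive $K_i(\mathbf c,z)$ for all $i$-good pairs, for $i=m,m-1,\dots,0$.

\smallskip\noindent\textbf{Step 1: the case $i=m$.}
If $\mathbf c=0$, then $|z|\le m\Delta$, and $\neg S_{m,z}$ is in (B2). Otherwise $c_h\ne0$ for some $h$, so $E_{m,h,0,0}$ is a literal of $D_{m,h,c_h}$. This literal is derived from $U_{m,h,0}$, $T_{h,0,0}$ and (E). In both cases $K_m(\mathbf c,z)$ follows by weakening.

\smallskip\noindent\textbf{Step 2: one block.}
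For $i\ge1$ and $c'\ne c+\rho g$, we derive
\begin{equation}\label{eq:transfer}
\neg R_{i,\rho}\vee\neg G_{i,h,g}\vee\neg E_{i,h,u,c'}\vee D_{i-1,h,c}.
\end{equation}
Fix $v\in V$. Resolving (B3) and (A3) with the first two clauses of (E) gives
\begin{gather*}
\neg X_{i,h,v}\vee\neg R_{i,\rho}\vee\neg E_{i,h,u,c'}\vee U_{i-1,h,u-\rho v},\\
\neg X_{i,h,v}\vee\neg G_{i,h,g}\vee\neg E_{i,h,u,c'}\vee T_{h,u-\rho v,c'-\rho g}.
\end{gather*}
Resolving both with the third clause of (E) gives
\[
\neg X_{i,h,v}\vee\neg R_{i,\rho}\vee\neg G_{i,h,g}\vee\neg E_{i,h,u,c'}\vee E_{i-1,h,u-\rho v,c'-\rho g}.
\]
The last literal belongs to $D_{i-1,h,c}$, because $c'-\rho g\ne c$. Resolving these clauses, for all $v$, with $\bigvee_vX_{i,h,v}$ gives \eqref{eq:transfer}.

\smallskip\noindent\textbf{Step 3: from $i$ to $i-1$.}
Let $(\mathbf c,z)$ be $(i-1)$-good. For all $\rho$, $\eta$ and $\mathbf g\in\Z_q^\ell$, we derive
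\begin{equation}\label{eq:case}
\neg R_{i,\rho}\vee\neg Y_{i,\eta}\vee\bigvee_h\neg G_{i,h,g_h}\vee K_{i-1}(\mathbf c,z).
\end{equation}
If $|\eta-\sum_hg_h|>\Delta$, this is a weakening of (A4). Otherwise
\[
\Big|(z+\rho\eta)-\sum_h(c_h+\rho g_h)\Big|\le(i-1)\Delta+\Delta ,
\]
so $K_i(\mathbf c+\rho\mathbf g,z+\rho\eta)$ has already been derived. Resolve its literal $\neg S_{i,z+\rho\eta}$ with (B4). Each of its other literals is some $E_{i,h,u,c'}$ with $c'\neq c_h+\rho g_h$. Resolve it with \eqref{eq:transfer} for $c=c_h$ and $g=g_h$. The result is \eqref{eq:case}.

Now eliminate the literals $\neg G$ from the clauses \eqref{eq:case} using (A1), one block at a time. Then eliminate $\neg Y$ and $\neg R$ using (B1). This leaves $K_{i-1}(\mathbf c,z)$.

\smallskip\noindent\textbf{Step 4: the contradiction.}
The pair $(0,0)$ is $0$-good, so we have $K_0(0,0)$. Its literal $\neg S_{0,0}$ is removed by (B2). Each other literal is some $E_{0,h,u,c'}$ with $c'\neq0$. Its negation follows from (E) and $\neg U_{0,h,u}$ if $u\ne0$, and from (E) and $\neg T_{h,0,c'}$ if $u=0$. We obtain $\bot$.

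\smallskip
Each family of inferences above is indexed by a constant number of elements of $\Z_q^\ell$ and a constant number of parameters with range $n^{O(1)}$. There are $q^{O(\ell)}$ variables. Hence the refutation can be written down in time $q^{O(\ell)}$.
\end{proof}

\subsection{The lower bound for circuits}

\begin{theorem}\label{thm:lwe}
There is a constant $\lambda$ such that the following holds for all large $n$, with $N\defas2^{\lambda\sqrt n\log n}$. One can construct in time $N$ a pair $(A,B)$ over $\euf\cup\larat$, whose shared symbols are Boolean variables, and a DTC proof $\Pi$ for it with $\|\Pi\|\le N$, such that every circuit computing an interpolant has size at least $\mathsf H(n)-N$. In particular:
\begin{enumerate}
\item[(i)] if $\mathsf H(n)\ge2^{n^\delta}$ for some $\delta>1/2$ and infinitely many $n$, then the circuit size of interpolants is not polynomially bounded in the size of DTC proofs;
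\item[(ii)] if $\mathsf H(n)=2^{\Omega(n)}$, then these interpolants need size $N^{\Omega(\log N/(\log\log N)^2)}$.
\end{enumerate}
Moreover, a polynomial-time interpolation algorithm for DTC proofs would solve LWE in time $2^{O(\sqrt n\log n)}$.
\end{theorem}

\begin{proof}
For each variable $T=T_{h,u,c}$, take a rational variable $a=a_{h,u,c}$. For each variable $U=U_{i,h,u}$, take a rational variable $b=b_{i,h,u}$. Let $f$ and $f'$ be two function symbols. We obtain $A$ and $B$ by adding to $A^\circ$ and $B^\circ$, respectively, the clauses
\[
\begin{array}{llll}
\text{in }A:&\neg T\vee(a=0),&T\vee(a=1),&(f(a)=a);\\
\text{in }B:&\neg U\vee(b=0),&U\vee(b=2),&(f'(b)=b).
\end{array}
\]
The unit clauses serve only to make $a$ and $b$ interface variables. Lemma~\ref{lem:complete} remains true for $A$ and $B$, with $f$ and $f'$ interpreted as the identity.

Let $E=E_{i,h,u,c}$ be the mixed equality $(a_{h,u,c}=b_{i,h,u})$. The clauses
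\[
\neg(a=0)\vee\neg(b=0)\vee E\qquad\text{and}\qquad\neg E\vee\neg(a=\iota)\vee\neg(b=\iota'),
\]
for $(\iota,\iota')\in\{(0,2),(1,0),(1,2)\}$, are $\larat$-lemmas with splittings of constant size. The first of them yields $\neg U\vee\neg T\vee E$. From $(a=0)\vee(a=1)$ and the other lemmas we get $\neg E\vee\neg(b=2)$, and hence $\neg E\vee U$. From $(b=0)\vee(b=2)$ we likewise get $\neg E\vee\neg(a=1)$, and hence $\neg E\vee T$. So each clause of (E) has a derivation of constant size. Lemma~\ref{lem:short} now gives a DTC proof of size $q^{O(\ell)}=2^{O(\sqrt n\log n)}$.

By Lemma~\ref{lem:complete}, an interpolant is true at $\mu(M,y)$ if $(M,y)$ is close, and false if it is far. By Lemma~\ref{lem:closefar}, composing it with the circuit for $\mu$ gives a distinguisher with advantage $1-o(1)$. For $\lambda$ large enough, the circuit for $\mu$ has size at most $N$, and the bound $\mathsf H(n)-N$ follows.

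For (i), note that $N^{O(1)}=2^{o(n^\delta)}$. For (ii), note that $n=\Theta(\log^2N/(\log\log N)^2)$. For the last claim, construct $\Pi$, run the algorithm, and evaluate its output at $\mu(M,y)$.
\end{proof}

\subsection{Consequences for propositional proofs}

The system Res(2) extends Resolution to disjunctions of conjunctions of at most two literals. It has the axioms $l\vee\neg l$, weakening, introduction of conjunctions, and the cut that derives $C\vee C'$ from $C\vee(l_1\wedge l_2)$ and $C'\vee\neg l_1\vee\neg l_2$. A proof system has \emph{feasible interpolation} if every pair has an interpolant whose circuit size is polynomial in the size of its shortest refutation.

Resolution is \emph{weakly automatable} if there is a polynomial-time algorithm that, given a CNF formula $\phi$ and a number $N$ in unary, rejects when $\phi$ is satisfiable and accepts when $\phi$ has a resolution refutation of size at most $N$ \cite{pud03,ab}.

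\begin{corollary}\label{cor:res}
Suppose that $\mathsf H(n)\ge2^{n^\delta}$ for some $\delta>1/2$ and infinitely many $n$. Then Res(2) does not have feasible interpolation, and Resolution is not weakly automatable.
\end{corollary}

\begin{proof}
In $\Pi^\circ$, replace each literal $E_{i,h,u,c}$ by $U_{i,h,u}\wedge T_{h,u,c}$, and each literal $\neg E_{i,h,u,c}$ by $\neg U_{i,h,u}\vee\neg T_{h,u,c}$. The clauses (E) become derivable from axioms in a constant number of steps, and resolutions on the atoms $E$ become cuts. So $A^\circ\wedge B^\circ$ has a Res(2) refutation of size $q^{O(\ell)}$. By Lemmas~\ref{lem:closefar} and~\ref{lem:complete}, its interpolants need circuits of size $\mathsf H(n)-q^{O(\ell)}$. This proves the first claim.

For the second, given $(M,y)$, let $\phi$ be the restriction of $A^\circ$ by $\mu(M,y)$. If $(M,y)$ is close, then $\phi$ is satisfiable. If it is far, extend $\mu(M,y)$ to a model of $B^\circ$, and substitute these values into $\Pi^\circ$. Replace $E_{i,h,u,c}$ by $T_{h,u,c}$ if $U_{i,h,u}$ is true, and by false otherwise. The clauses of $B^\circ$ and (E) become true or tautological. Resolution is closed under such substitutions without increase in size, so $\phi$ has a refutation no larger than $\Pi^\circ$. A weak automating algorithm would therefore separate close from far pairs in time $q^{O(\ell)}$. This would give $\mathsf H(n)=2^{O(\sqrt n\log n)}$.
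\end{proof}

The second reduction is uniform, so hardness of LWE against algorithms is enough for it. If LWE has no $2^{o(n)}$-time distinguisher, it also excludes weak automation in time $N^{o(\log N/(\log\log N)^2)}$.

\subsection{Discussion}

Kraj\'{\i}\v{c}ek and Pudl\'ak \cite{kp} introduced the use of cryptography against feasible interpolation, for Extended Frege. The method was extended to $\mathrm{TC}^0$-Frege \cite{bpr} and, under a subexponential assumption, to Frege systems of sufficiently large constant depth \cite{bdgmp}. Arteche, Carenini and Gray \cite{acg} based such results on LWE. Del Pia \cite{delpia} recently proved lattice hardness for 0/1 integer programs of Chv\'atal rank one. In SMT, resolution modulo $\euf$ with arbitrary new literals simulates Frege \cite{rkg}. Our proofs are much more restricted, since their only new atoms are equalities between input variables.

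Atserias and Bonet \cite{ab} showed that weak automatability of Resolution is equivalent to feasible interpolation for Res(2), in its algorithmic form. The substitution in the proof of Corollary~\ref{cor:res} follows their argument. Weak automatability of Resolution would put parity games in polynomial time \cite{bpt}. The NP-hardness theorem of Atserias and M\"uller \cite{am} concerns finding resolution proofs, and does not exclude weak automatability. We know of no earlier cryptographic hardness result for this problem.

The close and far witnesses express the usual duality behind Regev's cryptosystem \cite{regev}. Cutting a sum into $\sqrt n$ blocks is the classical way of computing parity in depth three. Vardi \cite{vardi} recently used tables of block inner products to derive hardness of learning juntas from LWE, with the same threshold $\delta>1/2$. What we add is Lemma~\ref{lem:short}: with such tables, the inconsistency of the two witnesses has a short proof, in which the two sides interact only through conjunctions of two variables.

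\section{Conclusions and Future Work}\label{sec:concl}

We have removed the convexity and \ie-locality hypotheses from DTC interpolation, while keeping the linear bound where they hold. For ordinary quantifier-free interpolants, the worst-case cost is now known: it lies between $(W/k)^k$ and $O(\|\Pi\|^2(1+W/k)^k)$. Under subexponential hardness of LWE, no other efficiently evaluable representation makes the cost polynomial.

The result for circuits falls short of a tight bound in two ways. First, it is conditional. Some assumption is currently unavoidable for pairs like those of \S\ref{sec:lwe}, since they have small interpolating circuits if $\mathrm{NP}\subseteq\mathrm{P/poly}$. It would be interesting to rely only on polynomial hardness of LWE. Second, our lower bound for circuits is quasipolynomial, whereas the upper bound is exponential, and we do not know which is closer to the truth. Finally, we have not implemented Algorithm~1, and its behaviour on the proofs that solvers actually produce remains to be evaluated.

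\end{document}
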